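\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\XX}{{\mathbb X}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}

\newtheorem{thm}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}

\numberwithin{equation}{section}

\begin{document}
\title[Pinning by a Defect Line]{Pinning by a Defect Line in the KPZ Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider directed polymers in dimension $1+1$ that collect a small reward along a line. We will show that every positive reward increases the limiting free energy, provided that the unperturbed model converges to the directed landscape and its mean free energy has a correction of order at most $n^{1/3}$. In particular, an arbitrarily weak localized source changes the growth rate of the KPZ equation, and an arbitrarily weak reinforcement of the diagonal pins the log-gamma polymer. The proof locates a geodesic through the maximum of a two-sided Brownian motion.
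\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction}
This article starts from the work of R. Basu, V. Sidoravicius and A. Sly \cite{BSS} on the \emph{slow bond problem} of Janowsky and Lebowitz \cite{JL}. Take a directed path in a planar random environment, and pay it a reward $\epsilon>0$ for each visit to a fixed line (a columnar defect). The line \emph{pins} the path if the reward changes the limiting free energy. Does every $\epsilon>0$ pin? In terms of growing interfaces, the question goes back to Wolf and Tang \cite{WT}. It is a borderline question, because a path of length $n$ wanders a distance $n^{2/3}$ and so earns about $\epsilon n^{1/3}$, which is also the order of the fluctuations of the free energy. Renormalization arguments predicted that the pinning threshold is zero \cite{BK,HN,TL}, while some simulations pointed to a positive threshold \cite{HTN}.

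It was proved in \cite{BSS} that the threshold is zero for Poissonian and for exponential last-passage percolation. Sarkar, Sly and Zhang \cite{SSZ} later showed that, in the exponential model, the effect of the defect is smaller than any power of $\epsilon$. These are zero temperature results, and they rest on detailed estimates for geodesics in the models concerned. For polymers at positive temperature, and for the Kardar-Parisi-Zhang (KPZ) equation itself, the question has to our knowledge remained open. The closest result is due to Alexander and Y\i ld\i r\i m \cite{AY}, who bound the threshold from above at high temperature without deciding whether it vanishes.

We will show that the threshold is zero for the KPZ equation and for the log-gamma polymer. Both statements follow from a general theorem: at zero or positive temperature, convergence to the directed landscape and a bound on the mean free energy imply that every attractive defect line pins. The theorem needs no rate of convergence, and no formula for the perturbed model.

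The overall plan is taken from \cite{BSS}. One averages over the position of the line, and adds up the gains of nearly optimal detours on many scales. The difficulty is to show that such detours occur on every scale with probability bounded from below, since the environment seen from a geodesic is not a typical one. For this we use the method with which L\'opez and Pimentel \cite{LP}, following Cator and Pimentel \cite{CP}, studied geodesic forests. The root of a point to substrate geodesic sits at the maximum of a two-sided random walk made of Busemann increments. The chance that a given site is the root is therefore a product of two one-sided probabilities, and by stationarity one can count roots over an interval. We will apply this to the point where a geodesic enters a thin time slab, and ask that the maximum be sharp enough to force the geodesic through a prescribed local pattern. Two-sided walks were also used to control geodesic crossings in \cite{BBS}, and the splitting of two profiles into their sum and difference is borrowed from Dauvergne, Sarkar and Vir\'ag \cite{DSV}.

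\section{Definitions and Results}

\subsection{Polymers with a defect line}
We treat lattice models, for which $\XX:=\ZZ$, together with the continuum model, for which $\XX:=\R$. The symbol $dx$ stands for counting measure or Lebesgue measure on $\XX$. A point $p=(x,s)\in\XX^2$ has \emph{position} $x$ and \emph{time} $s$. Below, $p=(x,s)$ and $q=(y,t)$ with $s<t$.

In a lattice model the vertices of the square lattice carry i.i.d. integrable weights, and $(x,s)$ denotes the vertex $(s+x,s-x)$. An up-right path $\pi$ from $p$ to $q$ has a position $\pi(k)$ at each integer time $k\in[s,t]$. Let $\omega(\pi)$ be the sum of the weights of all its vertices but the first. The \emph{free energy} is
$$F(p;q):=\log\sum_{\pi}e^{\omega(\pi)}\qquad\mbox{or}\qquad F(p;q):=\max_\pi\omega(\pi)\,,$$
at positive or zero temperature, respectively. The \emph{polymer measure} $Q_{p,q}$ gives $\pi$ a mass proportional to $e^{\omega(\pi)}$ in the first case, and is concentrated on the leftmost maximizer in the second.

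In the continuum model $F(p;q):=\log Z(p;q)$, where $Z$ is the fundamental solution of the stochastic heat equation $\partial_tZ=\frac12\partial_y^2Z+Z\dot W$ driven by space-time white noise. The field $Z$ is continuous and positive, and $Q_{p,q}$ is the Markovian measure on continuous paths from $p$ to $q$ whose finite dimensional densities are products of $Z$ divided by $Z(p;q)$ \cite{AJRS,AKQ}. We count this as a positive temperature model. By shear invariance,
\begin{equation}\label{shear}
F(x,s;y,t)+\frac{(y-x)^2}{2(t-s)}\stackrel{dist.}{=}F(0,0;0,t-s)\,,
\end{equation}
and this variable is integrable \cite{CG}.

A \emph{defect} is a bounded measurable function $V:\XX\to[0,\infty)$ with compact support and with
$$\epsilon:=\int V(x)\,dx>0\,.$$
The reward of a path is $V(\pi):=\int_{(s,t]}V(\pi(r))\,dr$, which is a sum in the lattice case. Thus $V=\epsilon\mathbf 1_{\{0\}}$ adds $\epsilon$ to each weight on the main diagonal. Define
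$$F^V(p;q):=F(p;q)+\log Q_{p,q}\big[e^{V(\pi)}\big]\qquad\mbox{or}\qquad F^V(p;q):=\max_\pi\{\omega(\pi)+V(\pi)\}\,,$$
according to the temperature, and let $Q^V_{p,q}$ be the corresponding polymer measure.

Free energies over time intervals with disjoint interiors are independent, and the law of $F$ is translation invariant. Besides this we will use three standard properties. The first is the composition rule
\begin{equation}\label{comp}
F^V(p;q)=\log\int e^{F^V(p;\xi,r)+F^V(\xi,r;q)}\,d\xi\,,\qquad s<r<t\,,
\end{equation}
in which $\log\int\exp$ becomes a maximum at zero temperature. The second is Jensen's inequality,
\begin{equation}\label{jensen}
F^V(p;q)\geq F(p;q)+Q_{p,q}[V(\pi)]\,.
\end{equation}
The third is the path crossing inequality (see \cite{AJRS} for the continuum model): for $x\leq x'$ and $y\leq y'$,
\begin{equation}\label{quad}
F(x,s;y',t)+F(x',s;y,t)\leq F(x,s;y,t)+F(x',s;y',t)\,.
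\end{equation}

\subsection{Pinning in the KPZ class}
The \emph{directed landscape} $\cL(x,s;y,t)$, $s<t$, is the random continuous field constructed in \cite{DOV} as the scaling limit of last-passage times. We recall its properties in Section \ref{facts}. Our assumption on the model is that there are constants $f\in\R$ and $a,b,C>0$ for which the following holds.

\begin{itemize}
\item[(A1)] With arguments rounded to $\XX$, the field
$$\frac{F\big(an^{2/3}x,ns;an^{2/3}y,nt\big)-fn(t-s)}{b\,n^{1/3}}$$
converges in distribution to $\cL(x,s;y,t)$, uniformly on compact subsets of $\{s<t\}$.
\item[(A2)] $\E F(0,0;0,n)\geq fn-Cn^{1/3}$ for all integers $n\geq1$.
\end{itemize}
By (A1), $F(0,0;0,n)/n\to f$ in probability. So $f$ is the limiting free energy without the defect.

\begin{thm}\label{main}
Assume {\rm(A1)} and {\rm(A2)}. For every defect $V$ there exists $\delta>0$ such that, a.s.,
$$\liminf_{n\to\infty}\frac{F^V(0,0;0,n)}{n}\geq f+\delta\,.$$
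\end{thm}

It follows that the perturbed polymer spends a positive fraction of its time on the defect.

\begin{coro}\label{contact}
Under the same assumptions,
$$\lim_{n\to\infty}\P\Big(Q^V_{(0,0),(0,n)}[V(\pi)]\geq\delta n/2\Big)=1\,.$$
\end{coro}

\begin{proof}
Applying Jensen's inequality under $Q^V$ gives $F\geq F^V-Q^V[V(\pi)]$, and at zero temperature this inequality is immediate. Now use Theorem \ref{main} and $F(0,0;0,n)/n\to f$.
\end{proof}

\subsubsection{Examples of solvable models}
The assumptions concern only the unperturbed model, and they are known in the following cases.
\newline

\noindent\paragraph{\bf KPZ Equation}
In the continuum model, $h(y,t):=F^V(0,0;y,t)$ is the Feynman-Kac form of the narrow wedge solution of
$$\partial_th=\tfrac12\partial_y^2h+\tfrac12(\partial_yh)^2+V(y)+\dot W\,.$$
Wu \cite{Wu} proved (A1), with $f=-1/24$, $a=2^{1/3}$ and $b=2^{-1/3}$. The lower tail estimate of Corwin and Ghosal \cite[Theorem 1.1]{CG} implies that
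$$\P\big(F(0,0;0,n)+n/24\leq-\lambda n^{1/3}\big)\leq Ce^{-c\lambda}$$
for all $n\geq1$ and $\lambda>0$, which gives (A2).
\newline

\noindent\paragraph{\bf Log-Gamma Polymer}
This is the positive temperature lattice model in which the exponential of a weight is the reciprocal of a gamma variable of shape $\theta>0$. Here $f=-2\Psi(\theta/2)$, where $\Psi$ is the digamma function. Up to a linear change of coordinates, (A1) is the convergence theorem of Zhang \cite{Zh}. Sepp\"al\"ainen \cite[Theorem 2.4]{Se} proved that, for $\lambda\geq1$ and large $n$,
$$\P\big(|F(0,0;0,n)-fn|\geq\lambda n^{1/3}\big)\leq C\lambda^{-3/2}\,,$$
which gives (A2). (Leaving out the weight of the first vertex affects neither statement.)
\newline

Theorem \ref{main} therefore settles the columnar defect problem for these two models.

\begin{coro}\label{examples}
For the KPZ equation with any defect $V$, a.s.
$$\liminf_{n\to\infty}h(0,n)/n>-1/24\,.$$
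For the log-gamma polymer with any $\theta>0$ and any reward $\epsilon>0$ on the diagonal, a.s.
$$\liminf_{n\to\infty}F^V(0,0;0,n)/n>-2\Psi(\theta/2)\,.$$
\end{coro}

\subsection{Detours of a geodesic}
Theorem \ref{main} comes from a statement about the landscape alone. A \emph{geodesic} from $(x,s)$ to $(y,t)$ is a continuous $\gamma:[s,t]\to\R$, with $\gamma(s)=x$ and $\gamma(t)=y$, such that
$$\cL(x,s;y,t)=\sum_{i=1}^k\cL\big(\gamma(r_{i-1}),r_{i-1};\gamma(r_i),r_i\big)$$
for every partition $s=r_0<\dots<r_k=t$.

Let $\gamma$ be a geodesic on $[0,1]$. A \emph{detour} $d$ of $\gamma$ consists of
\begin{itemize}
\item a time interval $[t,t']\subseteq[0,1]$;
\item two points $P_d=(v,u)$ and $P'_d=(v',u')$ with $t<u<u'<t'$;
\item a bounded open interval $I_d$ in which all geodesics from $P_d$ to $P_d'$ stay.
\end{itemize}
Its \emph{length} is $\tau_d:=u'-u$, and its \emph{cost} is
$$\Delta_d:=\cL(\gamma(t),t;\gamma(t'),t')-\cL(\gamma(t),t;P_d)-\cL(P_d;P'_d)-\cL(P'_d;\gamma(t'),t')\geq0\,.$$
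We say that $d$ is \emph{$\kappa$-cheap} if $|I_d|\,\Delta_d\leq\kappa\,\tau_d$. The meaning is that a line placed uniformly in $I_d$ pays, on average, an amount proportional to $\tau_d/|I_d|$ to a path that takes the detour. A family of detours is \emph{compatible} if, whenever $I_d\cap I_{d'}\neq\emptyset$ and $d\neq d'$, the time intervals of $d$ and $d'$ have disjoint interiors.

\begin{thm}\label{detours}
For every $\kappa>0$ there exist $A,c>0$ and, on an enlarged probability space, a random geodesic $\gamma$ on $[0,1]$ with $\gamma(0),\gamma(1)\in[-A,A]$, with the following property. For every $m\geq1$ there is a finite random compatible family $\cD_m$ of $\kappa$-cheap detours of $\gamma$, all with $I_d\subseteq[-A,A]$, such that
$$\E\sum_{d\in\cD_m}\tau_d\geq c\,m\,.$$
\end{thm}

The family $\cD_m$ will use $m$ geometric scales, and each of them contributes the same amount. This is how the borderline character of the problem shows up.

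\subsubsection{Conjectural picture and KPZ universality}
Assumption (A1) is expected to hold for a broad class of weight distributions, but for general weights it is open, and there Theorem \ref{main} remains conditional. The increase of the free energy is predicted to behave like $e^{-c/\epsilon}$ for small $\epsilon$ \cite{CLST,HN}. We obtain no rate, because (A1) carries none and the constant $c$ in Theorem \ref{detours} is not effective. Our argument also does not reach the slow bond problem for the partially asymmetric exclusion process, where we know of no substitute for \eqref{jensen}.

\section{Proofs}

\subsection{The directed landscape and a single detour}\label{facts}
We will use the following facts.

\begin{itemize}
\item[(L1)] For $s<r<t$,
$$\cL(x,s;y,t)=\max_\xi\{\cL(x,s;\xi,r)+\cL(\xi,r;y,t)\}\,.$$
The restrictions of $\cL$ to time intervals with disjoint interiors are independent. Its law is invariant under translations, spatial reflection and time reversal, and $r^{-1/3}\cL(r^{2/3}x,rs;r^{2/3}y,rt)$ is again a directed landscape. The variable $\cL(0,0;0,1)$ has the GUE Tracy-Widom law, whose mean is not zero \cite[Section 10]{DOV}.

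\item[(L2)] There is an integrable random variable $\Xi$ such that, for all $x,y\in\R$ and $-1\leq s<t\leq2$,
$$\Big|\cL(x,s;y,t)+\frac{(y-x)^2}{t-s}\Big|\leq\Xi\,(t-s)^{1/4}(1+|x|+|y|)^{1/4}\,.$$
This is a weak form of \cite[Corollary 10.7]{DOV}.

\item[(L3)] A.s., any two points with different times are joined by a leftmost geodesic \cite[Lemma 13.2]{DOV}. Any sequence of geodesics on $[s,t]$ with convergent endpoints has a subsequence that converges uniformly to a geodesic \cite[Lemma 3.1]{DSV}. If geodesics $\sigma_k$ on $[s,t]$ converge uniformly to a geodesic $\sigma$, then $\sigma_k$ meets $\sigma$ for all large $k$ \cite[Theorem 1.18]{BGH}.

\item[(L4)] Let $B$ be a two-sided Brownian motion with variance $2|x|$, independent of $\cL$. For each $t>0$, the function $y\mapsto\sup_x\{B(x)+\cL(x,0;y,t)\}$, minus its value at $0$, has the law of $B$ \cite{MQR,NQR}.
\end{itemize}

If two geodesics meet at two times, then exchanging the pieces in between produces geodesics. Hence the pieces of a leftmost geodesic are leftmost geodesics. Also, the leftmost geodesic from $(x,s)$ to $(y,t)$ lies weakly to the left of every geodesic from $(x',s)$ to $(y',t)$ when $x\leq x'$ and $y\leq y'$.

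For $p=(x,s)$, $o=(\xi,r)$ and $q=(y,t)$, with $-1\leq s<r<t\leq2$, put
$$D(p,o,q):=\cL(p;q)-\cL(p;o)-\cL(o;q)\geq0\,.$$
This vanishes exactly when $o$ lies on a geodesic from $p$ to $q$. Let $\bar\xi$ be the position at time $r$ of the straight segment from $p$ to $q$. By (L2),
\begin{equation}\label{deficit}
\Big|D(p,o,q)-\Big(\frac1{r-s}+\frac1{t-r}\Big)(\xi-\bar\xi)^2\Big|\leq3\,\Xi\,(t-s)^{1/4}(1+|x|+|y|+|\xi|)^{1/4}\,.
\end{equation}
In particular, if $o$ lies on a geodesic from $p$ to $q$, then
\begin{equation}\label{wander}
4(\xi-\bar\xi)^2\leq3\,\Xi\,(t-s)^{5/4}(1+|x|+|y|+|\xi|)^{1/4}\,.
\end{equation}

The first step is to find a pattern of positive probability that contains a cheap detour, at some distance to the right of the geodesic.

\begin{lem}\label{pattern}
Let $\kappa>0$. There exist $\eta,\rho\in(0,1)$, times $0<u<u'<1$, positions $v,v'$ and a bounded open interval $I$ such that the following event $\cE$ has positive probability.
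\begin{itemize}
\item[(i)] For all $x,y\in[-\eta,\eta]$, the leftmost geodesic $\sigma$ from $(x,0)$ to $(y,1)$ satisfies $\rho\leq\xi-\sigma(s)\leq1/\rho$ for all $\xi\in I$ and $s\in[0,1]$.
\item[(ii)] Every geodesic from $(v,u)$ to $(v',u')$ stays in $I$.
\item[(iii)] For all $x,y\in[-\eta,\eta]$,
$$\cL(x,0;y,1)-\cL(x,0;v,u)-\cL(v,u;v',u')-\cL(v',u';y,1)\leq\frac{\kappa(u'-u)}{|I|}\,.$$
\end{itemize}
\end{lem}

\begin{proof}
Call a geodesic from $(y,0)$ to $(y,1)$ a $y$-geodesic. We claim that it cannot be a.s. true that, for every $y\in\R$, all $y$-geodesics have the same maximum $m(y)$.

Suppose it is. Then $m(y)\geq y$, and $m$ is continuous by the compactness in (L3). We check that $m$ is locally constant on the open set $O:=\{y:m(y)>y\}$. Let $y_k\to y\in O$. Along a subsequence, $y_k$-geodesics $\sigma_k$ converge uniformly to a $y$-geodesic $\sigma$. Choose $\beta\in(0,1/2)$ such that $\sigma<m(y)$ on $[0,\beta]\cup[1-\beta,1]$. For large $k$ the same bound holds for $\sigma_k$, and by (L3) the path $\sigma_k$ meets $\sigma$ both in $[0,\beta]$ and in $[1-\beta,1]$. Between two such meeting times replace $\sigma_k$ by $\sigma$. The result is a $y_k$-geodesic with maximum $m(y)$, so $m(y_k)=m(y)$. As every sequence $y_k\to y$ has such a subsequence, $m$ is constant near $y$.

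Assume now that $m(0)>0$. Then $m=m(0)$ on the component of $O$ that contains $0$. A finite left endpoint $y<0$ of this component would satisfy $m(y)=m(0)>y$ by continuity, and so would belong to $O$. Hence $m(y)=m(0)$ for all $y\leq0$, which contradicts \eqref{wander} as $y\to-\infty$. So $m(0)=0$ a.s. By reflection, a.s. the only $0$-geodesic is identically zero, and then
$$\cL(0,0;0,1)=\cL(0,0;0,1/2)+\cL(0,1/2;0,1)\,.$$
Taking expectations and using (L1), we get $1=2\cdot2^{-1/3}$. This proves the claim.

Consider a realization with a point $y_*$ and two $y_*$-geodesics $\sigma,\sigma'$ such that $\max\sigma<\max\sigma'$. Choose a rational $u\in(0,1)$, and an open interval $I\ni\sigma'(u)$ with rational endpoints, such that $\inf I>\max\sigma$. By \eqref{wander}, there are an open interval $I'\ni\sigma'(u)$ and a rational $u'\in(u,1)$ such that $\sigma'(u')\in I'$ and all geodesics from $I'\times\{u\}$ to $I'\times\{u'\}$ stay in $I$.

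The left-hand side of (iii) vanishes at $x=y=y_*$, $v=\sigma'(u)$, $v'=\sigma'(u')$. By continuity, the inequality in (iii) holds for some rational $v,v'\in I'$ and all $x,y$ in some interval $[y_0-\eta,y_0+\eta]$, with $y_0$ and $\eta\in(0,1)$ rational. We take this interval to the left of $y_*$. Leftmost geodesics with both endpoints in it lie weakly to the left of $\sigma$, and they are bounded from below by \eqref{wander}. So they satisfy (i) for some rational $\rho\in(0,1)$.

There are countably many choices of $(y_0,\eta,\rho,u,u',v,v',I)$. By the claim, one of them works with positive probability. Translating by $y_0$ finishes the proof.
\end{proof}

\subsection{The Brownian profiles and the location of the root}
We now make a geodesic run through the pattern of Lemma \ref{pattern} on an arbitrarily small scale. The one-sided estimate that we need says that a Brownian motion stays below a steep curve with a probability of the same order as it stays below a constant.

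\begin{lem}\label{below}
Let $S$ be a Brownian motion with variance $4x$, started at $0$, and let $K>0$ and $\eta\in(0,1)$. There is $c_1>0$ such that, for all $T\geq1$,
$$\P\Big(S\leq1\mbox{ on }[0,T]\,,\ S(x)\leq-K(1+x)^{1/4}\mbox{ for }x\in[\eta,T]\Big)\geq\frac{c_1}{\sqrt T}\,.$$
\end{lem}

\begin{proof}
Put $X:=(1-S)/2$, a standard Brownian motion started at $1/2$, and let $\P^*$ be the law of the three-dimensional Bessel process started at $1/2$. An event $E$ that depends on $X|_{[0,T]}$, and on which this path is positive, has probability $\E^*[\mathbf 1_E/(2X(T))]$. Let
$$E_\infty:=\left\{2X(x)\geq1+K(1+x)^{1/4}\mbox{ for all }x\geq\eta\right\}\,.$$
We show that $\alpha:=\P^*(E_\infty)>0$. A three-dimensional Bessel process satisfies $X(x)/x^{1/4}\to\infty$ a.s., is monotone in its starting point, and dominates the Brownian motion that drives it. So, from all high enough starting points, it satisfies $2X(x)\geq1+K(2+x)^{1/4}$ for all $x\geq0$ with probability at least $1/2$. Since $X(\eta)$ is unbounded, the Markov property gives $\alpha>0$.

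As $\E^*X(T)^2=1/4+3T$, there is $M$ such that $\P^*(X(T)>M\sqrt T)\leq\alpha/2$ for all $T\geq1$. The probability in the statement is then at least $\alpha/(4M\sqrt T)$.
\end{proof}

Let $B^-$ and $B^+$ be independent two-sided Brownian motions with variance $2|x|$, independent of $\cL$. They play the role of weighted substrates at times $0$ and $1$. Given $A\geq4$, let
$$M_A:=\max_{x,y\in[-A,A]}\left\{B^-(x)+\cL(x,0;y,1)+B^+(y)\right\}\,,$$
let $(x,y)$ be the lexicographically first maximizer, and let $\gamma$ be the leftmost geodesic from $(x,0)$ to $(y,1)$. For a slab $[t,t+r]\subseteq[0,1]$ and $z\in\ZZ$, write $w:=r^{2/3}$ and
$$\cL_z(x,s;y,s'):=r^{-1/3}\cL\big(w(z+x),t+rs;w(z+y),t+rs'\big)\,,\quad 0\leq s<s'\leq1\,.$$

\begin{lem}\label{root}
Let $\cE$ and $\eta$ be as in Lemma \ref{pattern}. There exist $A\geq4$ and $c_0>0$ such that, for every slab $[t,t+r]\subseteq[0,1]$, the following has probability at least $c_0$. There is an integer $z$, with $|z|w\leq A/2$, such that $\cL_z\in\cE$ and
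\begin{equation}\label{enter}
|\gamma(t)-wz|<\eta w\,,\qquad|\gamma(t+r)-wz|<\eta w\,.
\end{equation}
\end{lem}

\begin{proof}
Define the point to substrate profiles
$$h^-_t(y):=\sup_{x\in\R}\{B^-(x)+\cL(x,0;y,t)\}\,,\qquad h^+_t(x):=\sup_{y\in\R}\{\cL(x,t;y,1)+B^+(y)\}\,,$$
with $h^-_0:=B^-$ and $h^+_1:=B^+$. Let $\cG_A$ be the event that
\begin{itemize}
\item all geodesics from $[-A,A]\times\{0\}$ to $[-A,A]\times\{1\}$ stay in $[-2A,2A]$, and
\item for all $t\in[0,1]$ and $|y|\leq A/2$, the suprema that define $h^\pm_t(y)$ are attained in $[-A,A]$.
\end{itemize}
By (L2), \eqref{wander} and $B^\pm(x)=o(|x|)$, a.s. $\cG_A$ occurs for all large $A$. Hence $\P(\cG_A)\to1$.

Fix the slab, and put $T:=3A/w$. There are at least $T/4$ integers $z$ with $|z|w\leq A/2$. For each of them let
\begin{align*}
g^-_z(x)&:=r^{-1/3}\big(h^-_t(w(z+x))-h^-_t(wz)\big)\,,\\
g^+_z(x)&:=r^{-1/3}\big(h^+_{t+r}(w(z+x))-h^+_{t+r}(wz)\big)\,.
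\end{align*}
By (L1) and (L4), $g_z^-$, $g_z^+$ and $\cL_z$ are independent, and the first two are Brownian motions. So $S_z:=g_z^-+g_z^+$, $S'_z:=g_z^--g_z^+$ and $\cL_z$ are independent as well. Their joint law does not depend on $z,t,r$ or $A$, and $S_z,S_z'$ are two-sided Brownian motions with variance $4|x|$.

Consider the rescaled advantage of crossing the slab from $x$ to $y$, instead of from $0$ to $0$:
\begin{align*}
H_z(x,y)&:=g_z^-(x)+\cL_z(x,0;y,1)+g_z^+(y)-\cL_z(0,0;0,1)\\
&\phantom{:}=\frac{S_z(x)+S_z(y)}2+R_z(x,y)\,,
\end{align*}
where
$$R_z(x,y):=\frac{S'_z(x)-S'_z(y)}2+\cL_z(x,0;y,1)-\cL_z(0,0;0,1)\,.$$
Let $\Theta$ be the largest oscillation of $S_z'$ on an interval of length at most one between $x$ and $y$. Then
$$\frac{S'_z(x)-S'_z(y)}2-(x-y)^2\leq\frac{(1+|x-y|)\Theta}2-(x-y)^2\leq\frac\Theta2+\frac{\Theta^2}{16}\,.$$
By Borel-Cantelli, $\Theta$ is at most a finite random constant times $(1+|x|+|y|)^{1/8}$. Together with (L2), this shows that there is a constant $K_0$ such that the event
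$$E_z:=\left\{\cL_z\in\cE\,,\ R_z(x,y)\leq K_0(1+|x|+|y|)^{1/4}\mbox{ for all }x,y\in\R\right\}$$
has probability at least $\P(\cE)/2$. Put $K:=3K_0+2$, and let
$$E'_z:=\left\{S_z\leq1\mbox{ on }[-T,T]\,,\ S_z(x)\leq-K(1+|x|)^{1/4}\mbox{ for }\eta\leq|x|\leq T\right\}\,.$$
The two sides of $S_z$ are independent, so Lemma \ref{below} gives $\P(E_z')\geq c_1^2/T$. Moreover, $E_z'$ is independent of $E_z$.

The events $E'_z$ are pairwise disjoint. Indeed, for two distinct values $z,z'$ we have $\eta\leq|z-z'|\leq T$, so on $E_z'\cap E'_{z'}$ both $S_z(z'-z)$ and $S_{z'}(z-z')$ would be negative, whereas their sum is zero. Therefore
$$\P\Big(\bigcup_z(E_z\cap E_z')\Big)\geq\frac T4\cdot\frac{\P(\cE)}2\cdot\frac{c_1^2}T=\frac{c_1^2\,\P(\cE)}8=:2c_0\,.$$
The constant $c_0$ does not depend on $A$. We now fix $A$ so that $\P(\cG_A)\geq1-c_0$.

It remains to prove \eqref{enter} on $\cG_A\cap E_z\cap E_z'$. If $x,y\in[-T,T]$ and $\ell:=\max\{|x|,|y|\}\geq\eta$, then
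\begin{equation}\label{sharp}
H_z(x,y)\leq\frac12-\frac K2(1+\ell)^{1/4}+K_0(1+2\ell)^{1/4}<0\,.
\end{equation}
On the other hand, since $\gamma$ is a geodesic that attains $M_A$,
$$h^-_t(\gamma(t))+\cL\big(\gamma(t),t;\gamma(t+r),t+r\big)+h^+_{t+r}(\gamma(t+r))\geq M_A\,,$$
while the second condition in $\cG_A$ and (L1) give
$$h^-_t(wz)+\cL(wz,t;wz,t+r)+h^+_{t+r}(wz)\leq M_A\,.$$
Thus $H_z(x,y)\geq0$ for $x:=\gamma(t)/w-z$ and $y:=\gamma(t+r)/w-z$. These two numbers lie in $[-T,T]$, by the first condition in $\cG_A$. By \eqref{sharp} they lie in $(-\eta,\eta)$.
\end{proof}

\noindent\paragraph{\bf Proof of Theorem \ref{detours}}
Take the data of Lemma \ref{pattern}, and take $A$, $c_0$ and $\gamma$ from Lemma \ref{root}. Choose an integer $N$ with $N^{-2/3}<\rho^2$. For each $r=N^{-j}$, $1\leq j\leq m$, divide $[0,1]$ into $1/r$ slabs of length $r$. If the event of Lemma \ref{root} occurs for the slab $[t,t+r]$, take the smallest $z$ that it provides, and put in $\cD_m$ the detour $d$ with time interval $[t,t+r]$ and
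$$P_d:=\big(w(z+v),t+ru\big)\,,\quad P_d':=\big(w(z+v'),t+ru'\big)\,,\quad I_d:=w(z+I)\,.$$
It is a detour by (ii), and $\tau_d=r(u'-u)$. By \eqref{enter} and (iii),
$$|I_d|\,\Delta_d\leq r^{2/3}|I|\cdot r^{1/3}\frac{\kappa(u'-u)}{|I|}=\kappa\,\tau_d\,.$$
The piece of $\gamma$ in the slab is a leftmost geodesic, so \eqref{enter} and (i) give
\begin{equation}\label{distance}
\rho\,r^{2/3}\leq\xi-\gamma(s)\leq r^{2/3}/\rho\quad\mbox{for all }\xi\in I_d\mbox{ and }s\in[t,t+r]\,.
\end{equation}
Also, (i) implies that $I\subseteq[\rho,1/\rho]$, and $w/\rho<1$. Hence $I_d\subseteq[-A,A]$.

Distinct slabs of the same length have disjoint interiors. Suppose that $d$ and $d'$ come from slabs of different lengths, and that $\xi\in I_d\cap I_{d'}$. By the choice of $N$, the two ranges for $\xi-\gamma(s)$ in \eqref{distance} are disjoint, so no time $s$ belongs to both slabs. Thus $\cD_m$ is compatible. Finally, by Lemma \ref{root},
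$$\E\sum_{d\in\cD_m}\tau_d\geq\sum_{j=1}^mN^j\cdot c_0\cdot N^{-j}(u'-u)=c_0(u'-u)\,m\,,$$
which proves the theorem. \qed

\subsection{From the landscape to the polymer}
Assume (A1) and (A2), and fix a defect $V$. Write $V_x:=V(\cdot-x)$ for the defect moved to position $x\in\XX$. For points $p_n=(x_n,s_n)\in\XX^2$ of the model, the notation $p_n\rightsquigarrow(x,s)$ means that $x_n/(an^{2/3})\to x$ and $s_n/n\to s$.

By Skorokhod's theorem, we may put a copy of the model for each $n$ on the same space as $\cL$ and $B^\pm$, in such a way that the convergence in (A1) holds a.s. We do so, and suppress the dependence of the copy on $n$. The next lemma says that a polymer collects the reward wherever the limiting geodesic goes.

\begin{lem}\label{occupation}
A.s. the following holds. Let $p_n\rightsquigarrow p=(x_0,s)$ and $q_n\rightsquigarrow q=(y_0,t)$, where $0\leq s<t\leq1$. Let $J$ be a bounded open interval in which all geodesics from $p$ to $q$ stay. Then
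$$\liminf_{n\to\infty}\frac1n\int_{an^{2/3}J}Q_{p_n,q_n}[V_x(\pi)]\,dx\geq\epsilon\,(t-s)\,.$$
\end{lem}

\begin{proof}
Fix $r\in(s,t)$. Put $r_n:=\lceil nr\rceil$ in the lattice case and $r_n:=nr$ in the continuum. The zeros of $\xi\mapsto D(p,(\xi,r),q)$ form a compact subset of $J$. Let $J'$ be an open interval that contains them and whose closure lies in $J$. For large $n$, and every $y\in an^{2/3}J'$, we have $\int_{an^{2/3}J}V(y-x)\,dx=\epsilon$. By Fubini's theorem and Fatou's lemma in the variable $r$, it is enough to prove that
\begin{equation}\label{follow}
Q_{p_n,q_n}\big(\pi(r_n)\in an^{2/3}J'\big)\to1\,.
\end{equation}

Put $D_n(p_n,o,q_n):=F(p_n;q_n)-F(p_n;o)-F(o;q_n)$. At positive temperature, the density of $\pi(r_n)$ at $y$ is $\exp(-D_n(p_n,(y,r_n),q_n))$. By (A1), $D_n/(bn^{1/3})$ converges to $D$, uniformly over rescaled positions in compact sets. So, for each fixed $L$, the density is at most $e^{-cn^{1/3}}$ on $an^{2/3}([-L,L]\setminus J')$, for some $c>0$ and all large $n$. The mass of this set tends to zero.

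For the positions beyond $L$ we use \eqref{quad}. Let $L>\max\{|x_0|,|y_0|\}$ and $k:=\lfloor an^{2/3}L\rfloor$. Let $p_n'$, $o_n$ and $q_n'$ be the points with position $k$ and with the times of $p_n$, $r_n$ and $q_n$, respectively. For $y\geq k$ and large $n$,
\begin{align*}
F(p_n;y,r_n)&\leq F(p_n;o_n)+F(p_n';y,r_n)-F(p_n';o_n)\,,\\
F(y,r_n;q_n)&\leq F(o_n;q_n)+F(y,r_n;q_n')-F(o_n;q_n')\,.
\end{align*}
Adding these,
\begin{equation}\label{tail}
D_n(p_n,(y,r_n),q_n)\geq D_n(p_n',(y,r_n),q_n')+D_n(p_n,o_n,q_n)-D_n(p_n',o_n,q_n')\,.
\end{equation}
Since $\exp(-D_n(p_n',(y,r_n),q_n'))$ integrates to one,
$$Q_{p_n,q_n}(\pi(r_n)\geq k)\leq\exp\big(D_n(p_n',o_n,q_n')-D_n(p_n,o_n,q_n)\big)\,.$$
After division by $bn^{1/3}$, the exponent converges to
$$D\big((L,s),(L,r),(L,t)\big)-D\big(p,(L,r),q\big)\,.$$
By \eqref{deficit} the first term is $O(L^{1/4})$, and the second grows like $L^2$. So the limit is negative for large $L$. Positions below $-L$ are handled in the same way, and \eqref{follow} follows.

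At zero temperature $D_n\geq0$, with equality at the position of the maximizing path. The same estimates show that, for large $n$, $D_n>0$ outside $an^{2/3}J'$, where we use \eqref{tail} for the distant positions. This gives \eqref{follow} again.
\end{proof}

In the continuum, \eqref{comp} does not allow us to force the path through a single point. We therefore average over unit cells. Let $U,U'$ be independent and uniform on $[0,1]$ in the continuum model, and equal to $0$ in a lattice model. Let $\bar F^V(x,s;y,t)$ be the average of $F^V(x+U,s;y+U',t)$ over $U$ and $U'$, and define $\bar F$ and $\bar Q$ in the same way. Restricting the integral in \eqref{comp} to one cell and using Jensen's inequality, we get
\begin{equation}\label{super}
\bar F^V(p;q)\geq\bar F^V(p;o)+\bar F^V(o;q)
\end{equation}
for every point $o$ with an intermediate time. This remains true if the endpoints $p$ and $q$ are left unaveraged on both sides. Inequality \eqref{jensen}, the convergence in (A1) and, by Fatou's lemma, Lemma \ref{occupation} all carry over to $\bar F$ and $\bar Q$. So does (A2), by \eqref{shear}.

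Define the gain from a defect at position $x$ as
$$\Gamma_n(x):=\bar F^{V_x}(0,-n;0,2n)-\bar F(0,-n;0,2n)\geq0\,.$$

\begin{prop}\label{gain}
There exists $A>0$ such that
$$\lim_{n\to\infty}\frac1n\int_{|x|\leq Aan^{2/3}}\E\,\Gamma_n(x)\,dx=\infty\,.$$
\end{prop}

\begin{proof}
Apply Theorem \ref{detours} with $\kappa:=\epsilon/(2ab)$. Let
\begin{multline*}
Y:=\cL(0,-1;0,2)-\cL(0,-1;\gamma(0),0)\\
-\cL(\gamma(0),0;\gamma(1),1)-\cL(\gamma(1),1;0,2)\,.
\end{multline*}
This variable is non-negative, it is integrable by (L2), and it does not depend on $m$.

Fix $m$. For $\xi\in[-A,A]$, let $\cD(\xi):=\{d\in\cD_m:\xi\in I_d\}$. The detours in $\cD(\xi)$ have time intervals with disjoint interiors, so we can take all of them. Precisely, consider the chain that consists of the following points, in order of time and without repetitions:
\begin{itemize}
\item $(0,-1)$, $(\gamma(0),0)$, $(\gamma(1),1)$ and $(0,2)$;
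\item $(\gamma(t),t)$, $P_d$, $P_d'$ and $(\gamma(t'),t')$, for each $d\in\cD(\xi)$ with time interval $[t,t']$.
\end{itemize}
Since $\gamma$ is a geodesic, the sum of $\cL$ over the consecutive pairs of this chain is
$$\cL(0,-1;0,2)-Y-\sum_{d\in\cD(\xi)}\Delta_d\,.$$

Now let $x\in\XX$ satisfy $|x|\leq Aan^{2/3}$, and put $\xi:=x/(an^{2/3})$. Map each point $(y,s)$ of the chain to $(\lfloor an^{2/3}y\rfloor,\lfloor ns\rfloor)$, and apply \eqref{super} to $\bar F^{V_x}$ along the resulting points. On the link from $P_d$ to $P_d'$ use \eqref{jensen}, and write $\bar Q_{d,n}$ for the averaged polymer measure of this link. On all other links use $\bar F^{V_x}\geq\bar F$. The terms linear in time cancel, and (A1) gives
$$\Gamma_n(x)\geq-bn^{1/3}\Big(Y+\sum_{d\in\cD(\xi)}\Delta_d+o(1)\Big)+\sum_{d\in\cD(\xi)}\bar Q_{d,n}[V_x(\pi)]\,.$$
The error $o(1)$ is uniform in $x$, because each realization involves only finitely many different chains.

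We integrate over $x$, and note that $d\in\cD(\xi)$ exactly when $x\in an^{2/3}I_d$. By Lemma \ref{occupation}, a.s.,
\begin{align*}
\liminf_{n\to\infty}\frac1n\int_{|x|\leq Aan^{2/3}}\Gamma_n(x)\,dx&\geq-2abAY+\sum_{d\in\cD_m}\big(\epsilon\,\tau_d-ab\,|I_d|\,\Delta_d\big)\\
&\geq-2abAY+\frac\epsilon2\sum_{d\in\cD_m}\tau_d\,,
\end{align*}
where the last step uses that the detours are $\kappa$-cheap. Since $\Gamma_n\geq0$, Fatou's lemma yields
$$\liminf_{n\to\infty}\frac1n\int_{|x|\leq Aan^{2/3}}\E\,\Gamma_n(x)\,dx\geq-2abA\,\E Y+\frac{\epsilon\,c\,m}2\,.$$
It remains to let $m\to\infty$.
\end{proof}

\noindent\paragraph{\bf Proof of Theorem \ref{main}}
By (A2), there is $C'$ such that
$$\E\bar F(0,-n;0,2n)\geq3nf-C'n^{1/3}\,.$$
The range of integration in Proposition \ref{gain} has measure $O(n^{2/3})$. So there are an integer $n$ and a position $x$, with $|x|\leq n$, such that $\E\,\Gamma_n(x)>C'n^{1/3}$. Fix them. By translation invariance,
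$$\E\bar F^V(-x,0;-x,3n)=\E\bar F^{V_x}(0,-n;0,2n)=3n(f+\delta)$$
for some $\delta>0$.

For a large integer $N$, put $k:=\lfloor N/(3n)\rfloor-1$. Apply \eqref{super} along the points $(-x,3nj)$, $1\leq j\leq k$, leaving the endpoints $(0,0)$ and $(0,N)$ unaveraged. This gives
$$F^V(0,0;0,N)\geq\zeta+\sum_{j=1}^{k-1}\bar F^V\big(-x,3nj;-x,3n(j+1)\big)+\zeta_N\,,$$
where $\zeta$ and $\zeta_N$ come from the first and the last link. The last link has an integer duration in $[3n,6n)$. Thus $\zeta$ and $\zeta_N$ are integrable and have only finitely many possible laws, and $(\zeta+\zeta_N)/N\to0$ a.s. by Borel-Cantelli. The terms of the sum are i.i.d. with mean $3n(f+\delta)$. By the strong law of large numbers, a.s.
$$\liminf_{N\to\infty}\frac{F^V(0,0;0,N)}N\geq f+\delta\,,$$
and the proof is complete. \qed
\newline

\begin{rem}
In a lattice model, the constant reward on the diagonal may be replaced by i.i.d. non-negative rewards with mean $\epsilon>0$, independent of the weights. The free energy is convex in the rewards, so the mean of each block in the last proof can only increase. For exponential last-passage percolation, {\rm(A1)} and {\rm(A2)} hold by \cite{DV} and \cite{LR}. An exponential variable of rate less than one is the sum of a rate one exponential variable and an independent non-negative variable. So the slow bond theorem of \cite{BSS} is recovered as a special case.
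\end{rem}

\end{document}
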